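\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcR}{\mathcal{R}}
\newcommand{\mcS}{\mathcal{S}}
\newcommand{\mcZ}{\mathcal{Z}}
\newcommand{\dto}{\dashrightarrow}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}

\title[Parametrization of rational points]
{Finite parametrization of the rational points of cubic hypersurfaces}
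\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the problem of describing all rational points of a smooth cubic hypersurface over a number field by rational functions of free parameters, and obtain three results. (1) In dimension at least $4$, finitely many such formulas give every rational point. (2) In the same range, each $R$-equivalence class is exactly the set of values of one formula. (3) In dimension at least $10$ over a totally imaginary field, a single formula gives every rational point.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a projective variety over a number field $k$. A \emph{parametrization} of $X$ is a $k$-morphism $\Phi:U\to X$, where $U$ is a non-empty open subset of an affine space of any dimension, and its \emph{values} are the points of $\Phi(U(k))$. To solve the equations of $X$ completely, in the classical sense, is to give finitely many parametrizations whose values exhaust $X(k)$. When this is possible we say that $X$ admits a \emph{finite parametrization}.

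For quadrics the problem is solved by projection from a point, and cubic hypersurfaces are the next case. A smooth cubic hypersurface of dimension at least $2$ with a rational point is unirational, by work of Segre, Manin and Koll\'ar \cite{Manin, Kollar02}. A unirational parametrization, however, usually misses most rational points. The values of any parametrization lie in one class for Manin's $R$-equivalence \cite{Manin}, so a finite parametrization can exist only if $X(k)/R$ is finite. The converse is not formal, since the rational curves which join the points of a class need not have bounded degree, and need not move in a rational family.

Colliot-Th\'el\`ene and Sansuc \cite[Section 2.8]{CTS87} showed that a geometrically rational surface admits a finite parametrization if its universal torsors with a rational point are stably rational. This hypothesis holds for Ch\^atelet surfaces \cite{CTSSD} and for del Pezzo surfaces of degree $4$ \cite{TschinkelZhang}. It fails in general \cite{STZ}; we refer to the introduction of that paper for the present state of the problem. On a smooth cubic hypersurface of dimension at least $3$ the universal torsor is the punctured cone, so this method applies only when the hypersurface is itself stably rational. We know of no published result that gives a finite parametrization for all smooth cubic hypersurfaces of some dimension. Our main theorem does so from dimension $4$ on. We write $x\circ y$ for the third point of intersection of $X$ with the line through $x$ and $y$.

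\begin{thm}\label{thm:main}
Let $X$ be a smooth cubic hypersurface of dimension at least $4$ over a number field $k$, with $X(k)\neq\emptyset$. Then $X$ admits a finite parametrization. More precisely, there are a parametrization $\Phi:U\to X$ and points $a_1,\ldots,a_r\in X(k)$ such that every point of $X(k)$ has the form $a_i\circ\Phi(u)$ with $u\in U(k)$.
\end{thm}

No closed subset of $X$ has to be excluded. For $k=\QQ$, the theorem says that a non-singular cubic form $f$ in six or more variables has finitely many solutions in integer polynomials, such that every integer zero of $f$ is proportional to a value of one of them at an integer point. The least number of formulas needed is given by the next result.

\begin{thm}\label{thm:classes}
Let $X$ be as in Theorem \ref{thm:main}. Then each of the finitely many $R$-equivalence classes of $X(k)$ is exactly the set of values of one parametrization. In particular, there is an integer $d$ such that any two $R$-equivalent points are joined by a morphism $\PP^1_k\to X$ of degree at most $d$.
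\end{thm}

There are earlier results on $R$-equivalence in higher dimension. C.~Zhang \cite[Theorem 7.6]{Zhang} bounds the number of classes that meet a dense open subset of a complete intersection of large dimension. For cubic hypersurfaces of dimension at least $10$ over a totally imaginary field, Tian and Zhang \cite[Lemma 5.2]{TianZhang}, following Madore \cite{Madore}, join two general points by a rational curve. Together with Theorem \ref{thm:classes}, this has the following consequence.

\begin{thm}\label{thm:one}
Let $X$ be a smooth cubic hypersurface of dimension at least $10$ over a totally imaginary number field $k$. Then $X(k)$ is the set of values of a single parametrization.
\end{thm}

We do not settle the problem for cubic surfaces or threefolds. The assumption on the dimension is essential in Lemma \ref{lem:open}.

The proof of Theorem \ref{thm:main} has a geometric half and an arithmetic half. The first shows that a dominant family of points of $X$ factors through an affine space, provided that its members lie on flex lines and are rationally equivalent to a fixed point. The second shows that rational points are obtained by secants from the quadratic points of one such family.

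Several of the tools have a history. Residual intersection with rational curves was used by Cassels and Coray \cite{Coray} to change the degree of a point, and Alexeev and Schreieder \cite{AS} add tangency conditions along a point of degree $4$. The secant map on a quadratic Weil restriction appears in \cite[Section 15]{Manin} and \cite{Kollar08}. The device of choosing a line through a rational point by weak approximation, and then working over the field of the two residual points, is used in \cite[Section 5]{TianZhang}. Our use of subsets of codimension $2$ is a simple case of the fibration method \cite{CTSSD, Skorobogatov}.

\section{Preliminaries}

All fields other than residue fields are extensions of $k$. We write $X=\{f=0\}\subset\PP(V)$, where $\dim V=n+2$ and $n\geq4$, and we assume that $X(k)\neq\emptyset$. A point of $\PP(V)$ and a vector representing it are denoted by the same letter.

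\subsection{Secants and tangents.}\label{sec:secant}
Let $f(a,b,c)$ be the symmetric trilinear form with $f(a,a,a)=f(a)$. The point
\[
x\circ y=f(x,y,y)\,x-f(x,x,y)\,y
\]
is defined when $x,y\in X$ are distinct and their line is not contained in $X$. For every $x\in X(K)$, the map $\iota_x:y\mapsto x\circ y$ is a birational involution of $X_K$.

Let $V_x=\{w: f(x,x,w)=0\}$ be the tangent hyperplane at $x$. The second fundamental form $Q_x(w)=f(x,w,w)$ is a quadratic form on the $n$-dimensional space $V_x/x$. Its rank is the rank of the differential of the Gauss map, which is a finite morphism. As the characteristic is $0$, it follows that
\begin{equation}\label{eq:rank}
\dim\{x\in X: \operatorname{rank}Q_x\leq r\}\leq r.
\end{equation}
If the tangent line at $x$ in the direction $w$ is not contained in $X$, its third point of intersection with $X$ is
\begin{equation}\label{eq:third}
f(w)\,x-3Q_x(w)\,w.
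\end{equation}

Let $X^\flat$ be the variety of pairs $(x,w)$, with $w\in\PP(V_x/x)$, such that $Q_x$ is non-degenerate, $Q_x(w)=0$ and $f(w)\neq0$. These are flex lines, and for them the point \eqref{eq:third} is $x$. The hyperplane sections of $X$ are geometrically integral by the Lefschetz theorem, so $Q_x$ does not divide $f|_{V_x}$. Hence $X^\flat$ is a fibrewise dense open subset of a smooth quadric bundle. Both $X$ and a quadric are birationally double covers of a projective space. Thus $k(X^\flat)$ is obtained from a purely transcendental extension of $k$ by two successive quadratic extensions.

\subsection{$R$-equivalence and rational maps.}
For a smooth geometrically irreducible $k$-variety $Y$ with smooth compactification $\overline Y$, put $\mcR_K(Y)=\overline Y(K)/R$. We use two standard facts; see \cite[Proposition 10]{CTS77}, \cite{Kollar04} and \cite[Section 6]{KahnSujatha}.
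\begin{itemize}
\item A rational map $g:Y\dto Y'$ induces maps $\mcR_K(Y)\to\mcR_K(Y')$, compatible with field extensions, which send the class of $y$ to that of $g(y)$ whenever $g$ is defined at $y$. They are bijective if $Y$ is birational over $Y'$ to $Y'\times\PP^r$.
\item Specialization gives a map $\mcR_{K((s))}(Y)\to\mcR_K(Y)$, which commutes with the induced maps.
\end{itemize}
The formal neighbourhood of a point of $\overline Y(K)$ exhibits that point as an iterated specialization of the generic point of $Y$. Therefore \emph{two composites of induced maps with source $Y$ agree over every field if they agree on the generic point of $Y$}.

For example, $\circ$ induces a commutative operation on $\mcR_K(X)$ with $(a\circ b)\circ b=a$. Formula \eqref{eq:third} is a rational map on a projective bundle over $X$, so it induces
\[
\rho:\mcR_K(X)\to\mcR_K(X).
\]
If $x$ lifts to $X^\flat(K)$, then $\rho(x)=x$.

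\begin{lem}\label{lem:move}
\begin{enumerate}
\item For every $O\in X(k)$ there is a dominant map $\varphi:\Aff^n\dto X$ with $\varphi(0)=O$. The same holds for smooth cubic surfaces.
\item Let $y,y'\in X(F)$ be $R$-equivalent. There is a rational map $\Aff^1\times X_F\dto X_F$, $(s,p)\mapsto\gamma_s(p)$, defined at the generic point of every fibre $\{s\}\times X_F$, with $\gamma_0=\mathrm{id}$ and $\gamma_1=\iota_y\iota_{y'}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) There is a dominant map $\varphi_0:\Aff^n\dto X$ by \cite{Kollar02}. After a translation of $\Aff^n$, the line through $O$ and $\varphi_0(0)$ meets $X$ in three distinct points. If $a$ is the third one, take $\varphi=\iota_a\varphi_0$.

(2) Choose $g_1,\ldots,g_r:\PP^1_F\to X$ with $g_1(0)=y$, $g_i(1)=g_{i+1}(0)$ and $g_r(1)=y'$. Take $\gamma_s=\iota_{g_1(0)}\iota_{g_1(s)}\cdots\iota_{g_r(0)}\iota_{g_r(s)}$.
\end{proof}

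\subsection{Parametrized points.}
\begin{defn}
For a field $K\supset k$, let $\mcP(K)\subset X(K)$ be the union of the sets $\Phi(U(K))$, where $\Phi:U\to X$ runs through the parametrizations \emph{defined over $k$}.
\end{defn}

These sets have the following properties.
\begin{enumerate}
\item[(P1)] If $x,y\in\mcP(K)$ and $x\circ y$ is defined, then $x\circ y\in\mcP(K)$.
\item[(P2)] We have $\mcP(K(s))\cap X(K)=\mcP(K)$, by specializing $s$.
\item[(P3)] Let $A$ be a quadratic \'etale $K$-algebra, let $P\in\Phi(U(A))$, and let $\bar P$ be its conjugate. If $P\circ\bar P$ is defined, it is the image of a $K$-point under the parametrization
\[
\Phi^{(2)}(d,b,c)=\Phi(b+c\sqrt d)\circ\Phi(b-c\sqrt d),
\]
which depends only on $\Phi$.
\end{enumerate}

\section{Proof of Theorem \ref{thm:main}}

The first two subsections are geometric and lead to Proposition \ref{prop:generic}. The other two apply it to a family of torsors over the cubic surfaces contained in $X$.

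\subsection{Rational curves tangent to $X$.}
For $m\geq1$, let $Y_m$ be the variety whose $K$-points are the pairs $Z=(q,P)$, where $q\in K[t]$ is monic and separable of degree $m$ and $P\in X(K[t]/q)$. Geometrically, $Z$ is a set of $m$ points $(P_i,\theta_i)$ of $X\times\Aff^1$ with distinct $\theta_i$. The variety $Y_m$ is smooth and geometrically irreducible, and $\mcR_K(Y_1)=\mcR_K(X)$. Taking unions makes
\[
M(K)=\coprod_{m\geq1}\mcR_K(Y_m)
\]
a commutative semigroup, which we write additively.

Let $E(Z)$ be the $K[t]$-module of those $g\in V\otimes K[t]$ for which $g(\theta_i)$ is a multiple of $P_i$ and $g'(\theta_i)\in V_{P_i}$, for all $i$. It has colength $m(n+2)$. If $u=t-\theta_i$ and $g=\lambda P_i+uw+u^2w'+\cdots$ lies in $E(Z)$, then
\begin{equation}\label{eq:jet}
f(g)=3\lambda\bigl(Q_{P_i}(w)+\lambda f(P_i,P_i,w')\bigr)u^2+O(u^3).
\end{equation}
Hence $f(g)=q^2r_g$ for a polynomial $r_g$. The coefficient of $u^2$ in \eqref{eq:jet} depends only on $g$ modulo $uE(Z)$, and it is not identically zero.

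Let $H(Z)\subset E(Z)$ be the subspace of elements of degree at most $m$. We call $g\in H(Z)$ \emph{good} if $r_g$ is separable of degree $m$ and prime to $q$. A good $g$ does not vanish at the roots of $r_g$, and its values there define the \emph{residual point} $\res(Z,g)\in Y_m(K)$. For $m=1$, a good $g$ parametrizes a tangent line, so $\res(Z,g)$ has class $\rho(Z)$.

We call $Z$ \emph{balanced} if $E(Z)$ has no non-zero element of degree less than $m$. In that case the coefficient of $t^m$ gives an isomorphism $H(Z)\to V\otimes K$, because $\dim H(Z)\geq n+2$. The determinant of a basis of $H(Z)$ then has degree $m(n+2)$, so this basis is also a basis of the module $E(Z)$. In particular, $g\mapsto g(\theta)$ is an isomorphism $H(Z)\to V\otimes K$ whenever $q(\theta)\neq0$.

\begin{lem}\label{lem:balanced}
For $m\geq2$, a general point of $Y_m$ is balanced. If $Z$ is balanced, a general element of $H(Z)$ is good.
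\end{lem}

\begin{proof}
We may work over an algebraically closed field. Put $a_{ij}=f(P_i,P_i,P_j)$. The elements of $E(Z)$ of degree less than $m$ are the polynomials $q\sum\lambda_jP_j/(t-\theta_j)$ with
\[
\sum_{j\neq i}\frac{a_{ij}}{\theta_i-\theta_j}\,\lambda_j=0\qquad(1\leq i\leq m).
\]
We need one $Z$ for which the determinant of this system is non-zero. For $m=2$ it is a non-zero multiple of $a_{12}a_{21}$, and for $m=3$ of $a_{12}a_{23}a_{31}-a_{13}a_{32}a_{21}$. Take the three points of $X$ on a transversal line, scaled so that $P_1+P_2+P_3=0$. Then $a_{12}=a_{23}=a_{31}=c\neq0$ and $a_{ji}=-a_{ij}$, so the two expressions are $-c^2$ and $2c^3$. For larger $m$, divide the points into groups of two or three, and translate the $\theta_i$ of different groups away from each other. In the limit the matrix is block diagonal and invertible.

Now let $Z$ be balanced and $g\in H(Z)$ general. Its leading coefficient is a general vector, so $\deg r_g=m$. Since $H(Z)$ generates $E(Z)$, formula \eqref{eq:jet} shows that $r_g$ is prime to $q$. The scheme of pairs $([g],\theta)$ with $q(\theta)\neq0$ and $f(g(\theta))=0$ is isomorphic to an open subset of $X\times\Aff^1$. It is smooth, so its general fibre over $\PP(H(Z))$ is reduced.
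\end{proof}

Let $m\geq2$. The pairs $(Z,[g])$ form a projective bundle over the balanced locus, so $\res$ induces
\[
\rho:\mcR_K(Y_m)\to\mcR_K(Y_m).
\]
The variety of triples $(Z,[g],\theta)$, with $Z$ balanced, $g$ good and $\theta$ a root of $r_g$, is identified by $y=g(\theta)$ with a dense open subset of $Y_m\times X\times\Aff^1$. Removing $(y,\theta)$ from $\res(Z,g)$ therefore induces
\[
\sigma:\mcR_K(Y_m)\times\mcR_K(X)\to\mcR_K(Y_{m-1}).
\]
By construction,
\begin{equation}\label{eq:peel}
\rho(Z)=y+\sigma(Z,y)\qquad\text{for all } Z\in\mcR_K(Y_m),\ y\in\mcR_K(X).
\end{equation}

\begin{lem}\label{lem:additive}
For $m\geq1$, $x\in\mcR_K(X)$ and $Z\in\mcR_K(Y_m)$ we have
\[
\rho(x+Z)=\rho(x)+\rho(Z),\qquad \sigma(x+Z,\rho(x))=\rho(Z).
\]
\end{lem}

\begin{proof}
It suffices to treat the generic point $((x,\theta_0),Z)$ of $Y_1\times Y_m$, over its function field $K$. The union $Z^+$ of $(x,\theta_0)$ and $Z=(q,P)$ is then balanced.

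We first find a good $h\in H(Z)$ such that $w=h(\theta_0)$ satisfies
\[
w\in V_x,\qquad f(w)\neq0,\qquad Q_x(w)\neq0.
\]
The first condition is linear in $h$, and defines a vector bundle over the open set of $(x,\theta_0,Z)$ where $\dim H(Z)=n+2$ and the condition is non-trivial. The other requirements are open, so one geometric example over this open set is enough. For a general pair $(x,w)$ with $w\in V_x$, we have $Q_x(w)\neq0$ and $w$ is a general vector of $V$. If $m\geq2$ this gives the example, since $h\mapsto h(\theta_0)$ is an isomorphism. If $m=1$, take two such pairs $(x,w)$ and $(P_1,w)$ with $V_x\neq V_{P_1}$, which is possible because the Gauss map is finite. Then let $h$ be a general parametrization of the line $P_1w$ with $h(\theta_1)$ proportional to $P_1$ and $h(\theta_0)=w$.

Since $H(Z^+)$ generates $E(Z^+)$, it contains some $g_1$ with $g_1(\theta_0)=x$. Consider
\[
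g=(t-\theta_0)h+s\,g_1\in H(Z^+)\otimes K[[s]].
\]
Modulo $s$ we have $r_g=(t-\theta_0)r_h$, which is separable of degree $m+1$. By Hensel's lemma, $r_g=(t-\theta(s))\tilde r$, where $\theta(0)=\theta_0$ and $\tilde r\equiv r_h$ modulo $s$. Formula \eqref{eq:jet} gives $q(\theta_0)^2r_g(\theta_0)=3sQ_x(w)+O(s^2)$, while $q(\theta_0)^2r_h(\theta_0)=f(w)$. Hence
\[
\theta(s)=\theta_0+cs+O(s^2),\qquad g(\theta(s))=s(x+cw)+O(s^2),
\]
where $c=-3Q_x(w)/f(w)\neq0$. Thus $g$ is good over $K((s))$. Its residual point is the union of $(y(s),\theta(s))$ and a point $Z(s)$ of $Y_m$, where $y(s)$ specializes to the point \eqref{eq:third} and $Z(s)$ specializes to $\res(Z,h)$. Over $K((s))$ we therefore have
\[
\rho(x+Z)=y(s)+Z(s),\qquad\sigma(x+Z,y(s))=Z(s),
\]
and specialization gives the two identities.
\end{proof}

\begin{lem}\label{lem:trace}
Let $m\geq2$ and $O\in X(k)$. There is a rational map $\tau:Y_m\dto X$ over $k$ such that $\tau(x+(m-1)O)=\rho^{m-2}(x)$ for all $K$ and all $x\in\mcR_K(X)$.
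\end{lem}

\begin{proof}
For $m=2$, use $x_1+x_2\mapsto(x_1\circ x_2)\circ O$. For $m\geq3$, the map $\sigma(\cdot,\rho(O))$ sends $x+(m-1)O$ to $\rho(x)+(m-2)\rho(O)$, by Lemma \ref{lem:additive}. By induction we obtain a composite of induced maps with the required property. Let $\tau\in X(k(Y_m))$ represent its value at the generic point. Then $\tau$ induces this composite.
\end{proof}

\begin{lem}\label{lem:cancel}
If $x,y\in X(K)$ have the same class in $\CH_0(X_K)$, then $\rho^j(x)=\rho^j(y)$ for some $j\geq0$.
\end{lem}

\begin{proof}
An \'etale $K$-algebra $A$, a point $P\in X(A)$ and a generator $\theta$ of $A$ define a class $[A,P]\in M(K)$. Suppose that $C$ is a finite \'etale cover of an affine open subset of $\PP^1_K$, with a morphism to $X$. Then its fibres over any two $K$-points have the same class. Indeed, given generators of the two fibres extend to a function on $C$, which defines a rational curve in $Y_m$.

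It follows that $[A,P]$ does not depend on $\theta$. It also follows that $[A',P]=d[A,P]$ for a field extension $A'/A$ of degree $d$, since a defining polynomial of $A'$ can be deformed linearly to a split one. Define a homomorphism from the zero-cycles of $X_K$ to the group completion of $M(K)$ by sending a closed point $P$ to $[K(P),P]$. By the above, it kills the push-forward of $\operatorname{div}(e)$ for every function $e$ with only simple zeros and poles on a smooth projective curve mapping to $X$. Such divisors generate all principal divisors on the curve, because by Bertini's theorem $e$ can be chosen with a simple zero at a given closed point and no other zero or pole in a given finite set. So the homomorphism factors through $\CH_0(X_K)$, and
\[
x+W=y+W\qquad\text{for some } m\geq1 \text{ and } W\in\mcR_K(Y_m).
\]

We show by induction on $m$ that such an equality implies the lemma. If $m=1$, then $x\circ W=y\circ W$, so $x=y$ in $\mcR_K(X)$. If $m\geq2$, pick $O\in X(k)$ and write $\rho(W)=O+W'$ by \eqref{eq:peel}. Applying $\rho$ gives
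\[
O+\rho(x)+W'=O+\rho(y)+W'.
\]
Applying $\sigma(\cdot,\rho(O))$ then gives $\rho^2(x)+\rho(W')=\rho^2(y)+\rho(W')$, and $\rho(W')$ has degree $m-1$.
\end{proof}

\subsection{From equivalence to parametrization.}
A rational curve defined over a function field $F$ is not a parametrization over $k$. We turn it into one by Weil restriction to a purely transcendental subfield, and then give the parameter of the curve different values on different conjugates.

\begin{lem}\label{lem:separate}
Let $F_0=k(z_1,\ldots,z_\delta)$ be purely transcendental, let $F/F_0$ be a finite extension, and write $F\otimes_{F_0}F=F\times F'$. Let $y,y'\in X(F)$ be $R$-equivalent, let $\varphi:\Aff^n\dto X$ be a dominant map over $k$, and let
\[
N:\Res_{F/F_0}(X\times\Aff^1)\dto X_{F_0}
\]
be a rational map. Let $K$ be the function field of $\Aff^{n+1}_F\times\Res_{F'/F}\Aff^{n+1}$, with generic point $((a,\theta),(a',\theta'))$. Then
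\[
N\bigl((\iota_y\iota_{y'}\varphi(a),\theta),(\varphi(a'),\theta')\bigr)\in\mcP(K).
\]
\end{lem}

\begin{proof}
Take $\gamma_s$ from Lemma \ref{lem:move}, and put $\Psi(s,a,\theta)=(\gamma_s\varphi(a),\theta)$. This is a rational map on $\Aff^{n+2}_F$, defined at the generic points of the hyperplanes $s=0$ and $s=1$. Hence $\Res_{F/F_0}\Psi$ is defined at the $K$-point $((1,a,\theta),(0,a',\theta'))$. Its value there is the argument of $N$ in the statement. This is a generic point of $\Res_{F/F_0}(X\times\Aff^1)$, so $N$ is defined at it. Finally, the composite of $\Res_{F/F_0}\Psi$ and $N$ is a rational map on an affine space over $F_0$. Regarding $z_1,\ldots,z_\delta$ as additional parameters makes it a parametrization over $k$.
\end{proof}

We apply this twice, first to the secant map and then to $\tau$.

\begin{lem}\label{lem:tower}
Let $F$ be obtained from $F_0=k(z_1,\ldots,z_\delta)$ by two successive quadratic extensions, and let $y,y'\in X(F)$ be $R$-equivalent. If $K\supset F$ and $y'\in\mcP(K)$, then $y\in\mcP(K)$.
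\end{lem}

\begin{proof}
Applying $P\mapsto P\circ\bar P$ for each of the two extensions gives a map $N:\Res_{F/F_0}X\dto X_{F_0}$. Here $F'$ is the product of $F$ and a quadratic \'etale $F$-algebra. Write $a'=(a_1,a_2)$ accordingly, and put $p=\iota_y\iota_{y'}\varphi(a)$. Lemma \ref{lem:separate} says that
\[
\bigl(p\circ\varphi(a_1)\bigr)\circ\bigl(\varphi(a_2)\circ\varphi(\bar a_2)\bigr)\in\mcP(F(\mathbf a)),
\]
where $\mathbf a$ denotes the set of all new variables, which we take to be independent over $K$. The four points in this formula are independent generic points of $X$. So (P3) and two applications of (P1) give $p\in\mcP(K(\mathbf a))$. The point $p'=y'\circ\varphi(a)$ also lies in $\mcP(K(\mathbf a))$, and $y=p\circ p'$. We conclude by (P1) and (P2).
\end{proof}

\begin{prop}\label{prop:generic}
Let $F$ be a finitely generated extension of $k(X^\flat)$, and let $x\in X(F)$ be the point given by $X^\flat\to X$. Assume that $2^e(x-O)=0$ in $\CH_0(X_F)$ for some $O\in X(k)$ and $e\geq0$. Then $x\in\mcP(F)$.
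\end{prop}

\begin{proof}
For every point $p$, the class of $2p+\rho(p)$ in $\CH_0$ is that of a line section. Hence $\rho^e(x)$ and $\rho^e(O)$ are rationally equivalent, and Lemma \ref{lem:cancel} gives $\rho^j(x)=\rho^j(O)$ for some $j$. But $\rho(x)=x$ already over $k(X^\flat)$. So $x$ is $R$-equivalent over $F$ to a point $O'\in X(k)$.

Choose a dominant $\varphi$ with $\varphi(0)=O'$, and a purely transcendental subfield $F_0\subset F$ such that $m=[F:F_0]$ is finite and at least $2$. Let $\tau$ be given by Lemma \ref{lem:trace} for $O'$. Apply Lemma \ref{lem:separate} with $(y,y')=(O',x)$, taking for $N$ the natural dominant map from $\Res_{F/F_0}(X\times\Aff^1)$ to $Y_m$ followed by $\tau$. We obtain
\[
z=\tau\bigl((\iota_{O'}\iota_x\varphi(a),\theta)+W\bigr)\in\mcP(K),
\]
where $K$ is purely transcendental over $F$ and $W\in Y_{m-1}(K)$ is given by $(\varphi(a'),\theta')$.

The point $z$ is defined over a much smaller field. Let $\mathbf b$ consist of the non-leading coefficients of the characteristic polynomial of $\theta'$ and the coordinates of $a'$ in the basis $1,\theta',\ldots,\theta'^{\,m-2}$. The map $(a',\theta')\mapsto\mathbf b$ is generically finite between affine spaces of dimension $(m-1)(n+1)$. So $a,\theta,\mathbf b$ are algebraically independent over $F$. The point $W$ depends only on $\mathbf b$, and therefore $z\in X(F_1)$, where
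\[
F_1=k(X^\flat)(a,\theta,\mathbf b)\subset K.
\]

We compute the class of $z$ over $F_1$. The point $\varphi(a)$ has class $O'$, so $\iota_{O'}\iota_x\varphi(a)$ has class $O'\circ(x\circ O')=x$. The rational map $\mathbf b\mapsto W$ is defined over $k$ on an affine space, so all its values have the same class. Taking a split polynomial and $a'=0$ shows that this class is $(m-1)O'$. Hence $z$ has class $\rho^{m-2}(x)=x$ in $\mcR_{F_1}(X)$. By Section \ref{sec:secant}, Lemma \ref{lem:tower} applies to the field $F_1$. It gives $x\in\mcP(K)$, and then $x\in\mcP(F)$ by (P2).
\end{proof}

\subsection{Torsors over cubic surface sections.}
For a $3$-plane $\Lambda\subset\PP(V)$, put $S_\Lambda=X\cap\Lambda$. For a line $\ell$, let $G_\ell$ be the Grassmannian of $3$-planes containing $\ell$. We call $S_\Lambda$ \emph{nodal} if it is a surface with at most ordinary double points. This includes the smooth case.

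\begin{lem}\label{lem:sections}
For every line $\ell$, a general $\Lambda\in G_\ell$ has $S_\Lambda$ smooth. Moreover, there is a dense open set of lines $\ell$ with the following properties.
\begin{enumerate}
\item The line $\ell$ is transversal to $X$.
\item The $\Lambda\in G_\ell$ with $S_\Lambda$ not nodal form a closed subset of codimension at least $2$.
\item The geometric monodromy group of the smooth surfaces $S_\Lambda$, $\Lambda\in G_\ell$, acting on the Picard group, is the Weyl group $W(E_6)$.
\end{enumerate}
\end{lem}

\begin{proof}
A general $S_\Lambda$ is smooth away from $\ell$ by Bertini's theorem. It is singular at $y\in\ell\cap X$ only if $\Lambda\subset\PP(V_y)$, which is a condition of codimension at least $2$ on $G_\ell$. Since $y$ varies in dimension at most $1$, the first assertion follows.

The pairs $(y,\Lambda)$ with $y\in X$ and $y\in\Lambda\subset\PP(V_y)$ form an irreducible variety of dimension $4n-9$. The point $y$ is an ordinary double point of $S_\Lambda$ exactly when $Q_y$ is non-degenerate on $\Lambda/y$, and by \eqref{eq:rank} this holds for a general pair. So the non-nodal locus has codimension at least $2$ in the Grassmannian of all $3$-planes, which has dimension $4n-8$. Counting flags $\ell\subset\Lambda$ gives (2).

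A general line lies in the axis of a Lefschetz pencil on a smooth threefold section of $X$. By Lefschetz theory, the vanishing cycles of this pencil form a root system which spans the primitive lattice $E_6$ of the cubic surface. They are therefore all the roots of $E_6$, and their reflections generate $W(E_6)$.
\end{proof}

As $X(k)$ is Zariski dense, we can fix $O\in X(k)$ such that the line joining $O$ to a general point of $X$ satisfies (1)--(3). Let $\mcB$ be the variety of $3$-planes $\Lambda$ through $O$ with $S_\Lambda$ a smooth surface, and let $\mcS\to\mcB$ be the family of these surfaces. Let $T$ be the $\mcB$-torus whose fibre $T_\Lambda$ has character group $\Pic\overline{S}_\Lambda$, the geometric Picard group. There is a $T$-torsor over $\mcS$ which restricts on each $S_\Lambda$ to the universal torsor trivial at $O$. \'Etale locally on $\mcB$, it is built from a basis of line bundles rigidified along $O$, and the rigidification makes it descend.

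For $(\Lambda,x)\in\mcS(K)$, let $c(\Lambda,x)\in H^1(K,T_\Lambda)$ be the class of the fibre of this torsor. It is killed by $|W(E_6)|=2^7\cdot3^4\cdot5$. We use the following theorem of Colliot-Th\'el\`ene \cite{CT83}, which rests on \cite{Bloch, CTS81}: \emph{for a smooth projective geometrically rational surface with a rational point over a field $K$ of characteristic $0$, evaluation of a universal torsor embeds the Chow group of zero-cycles of degree $0$ into the first Galois cohomology group of the N\'eron--Severi torus.} For $S_\Lambda$, this embedding sends $x-O$ to $c(\Lambda,x)$.

Let $\mcZ\to\mcS$ be the push-out of our torsor along multiplication by $2^7$ on $T$. A point $(\Lambda,x)\in\mcS(K)$ lifts to $\mcZ(K)$ if and only if $2^7c(\Lambda,x)=0$, and in that case $2^7(x-O)=0$ in $\CH_0(X_K)$. The variety $\mcZ^\flat=\mcZ\times_XX^\flat$ is smooth and irreducible, and it dominates $X^\flat$. Apply Proposition \ref{prop:generic} to its function field. We obtain a dense open subset $\mcZ^0\subset\mcZ^\flat$ and a parametrization $\Phi_1:U_1\to X$ such that the projection to $X$ factors as
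\begin{equation}\label{eq:factor}
\mcZ^0\longrightarrow U_1\overset{\Phi_1}{\longrightarrow}X.
\end{equation}
Fix a dense open subset $X^0\subset X\setminus\{O\}$, contained in the image of $\mcZ^0$, such that the line $OP$ satisfies (1)--(3) for every $P\in X^0$. The form $Q_P$ is non-degenerate on $X^0$.

Next we fix a finite set $\Sigma$ of places of $k$, containing the archimedean places and those above $2,3,5$, outside which $X$ has smooth reduction. We also require the following, for every finite extension $\kappa$ of the residue field at a place outside $\Sigma$.
\begin{enumerate}
\item[($\Sigma1$)] Every line over $\kappa$ lies in a $3$-plane over $\kappa$ which cuts $X_\kappa$ in a smooth surface.
\item[($\Sigma2$)] Through every $x\in X(\kappa)$ there is a line over $\kappa$ which is transversal to $X_\kappa$, and $Q$ is non-degenerate at its two other points of intersection.
\end{enumerate}
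Each condition asks for a $\kappa$-point in a fibre of a fixed open subscheme of a Grassmann bundle, over a base of finite type. The fibres in characteristic $0$ are non-empty, by Lemma \ref{lem:sections} and \eqref{eq:rank}, so all fibres are non-empty once $\Sigma$ is enlarged. Their complements have bounded degree, so they have $\kappa$-points when $\kappa$ is large. Thus a suitable $\Sigma$ exists.

\begin{lem}\label{lem:sieve}
Let $G$ be a Grassmannian over a number field $L$, and let $D\subset G$ be closed of codimension at least $2$. For each place $\nu$, let $\Omega_\nu\subset G(L_\nu)$ be open and non-empty. Assume that for almost all $\nu$, the set $\Omega_\nu$ contains every point whose reduction lies outside the reduction of $D$. Then the $L$-points lying in every $\Omega_\nu$ are Zariski dense.
\end{lem}

\begin{proof}
It is enough to find one point, since we may remove a proper subvariety from one $\Omega_\nu$. We may replace $G$ by the projective space of matrices whose rows span its points, because the matrices of lower rank have codimension at least $2$. By weak approximation, choose $y_0\notin D$ lying in $\Omega_\nu$ at the finitely many places excluded in the hypothesis. Then $y_0\in\Omega_\nu$ outside a finite set of places. Choose a general $y_1$ lying in $\Omega_\nu$ at the places of this finite set. The line $y_0y_1$ misses $D$, so its $L_\nu$-points lie in $\Omega_\nu$ for almost all $\nu$, and it meets $\Omega_\nu$ for all $\nu$. Weak approximation on this line gives the point.
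\end{proof}

\begin{lem}\label{lem:lift}
Let $L/k$ be a finite extension and $P\in X^0(L)$. Assume that $Q_P$ is isotropic over $L$, and that $P$ lifts to $\mcZ(L_\nu)$ for every place $\nu$ above $\Sigma$. Then $P\in\Phi_1(U_1(L))$.
\end{lem}

\begin{proof}
Let $\ell$ be the line $OP$. We shall show that the $\Lambda\in G_\ell(L)$ with $S_\Lambda$ smooth and $2^7c(\Lambda,P)=0$ are Zariski dense. Rational points are dense on tori and on isotropic smooth quadrics. It will follow that $L$-points are dense in the fibre of $\mcZ^\flat$ over $P$. This fibre meets $\mcZ^0$, so \eqref{eq:factor} will give the lemma.

For $\nu$ above $\Sigma$, let $\Omega_\nu\subset G_\ell(L_\nu)$ be the set of $\Lambda\in\mcB(L_\nu)$ such that $(\Lambda,P)$ lifts to $\mcZ(L_\nu)$. It is open, and non-empty by hypothesis. For the other $\nu$, let $\Omega_\nu$ be the set of $\Lambda$ such that the reduction of $S_\Lambda$ is nodal and is smooth at the reductions of $O$ and $P$. It is non-empty by ($\Sigma1$). Properties (1) and (2) of $\ell$ show that these sets satisfy the hypothesis of Lemma \ref{lem:sieve}.

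By (3) and Hilbert's irreducibility theorem, there is $\Lambda_0\in G_\ell(L)$ such that the Galois group acts on $\Pic\overline S_{\Lambda_0}$ through all of $W(E_6)$. Choose finitely many places of smooth reduction, not above $\Sigma$, whose Frobenius elements represent all conjugacy classes of $W(E_6)$. At these places, shrink $\Omega_\nu$ to the set of $\Lambda$ with the same reduction as $\Lambda_0$. By Lemma \ref{lem:sieve}, the $\Lambda\in G_\ell(L)$ lying in every $\Omega_\nu$ are Zariski dense. Fix one of them, and write $S=S_\Lambda$ and $c=c(\Lambda,P)$. The Galois image on $\Pic\overline S$ meets every conjugacy class of $W(E_6)$, so it is the whole group. We must show that the $l$-primary part $c_l$ of $c$ vanishes for $l=3,5$.

\emph{The class $c_l$ is locally trivial.} Above $\Sigma$ this holds by the choice of $\Omega_\nu$. At any other place $\nu$ we use a residue argument, as in \cite{Bright}. Let $S_0$ be the smooth locus of the reduction of $S$. It is geometrically integral, and $H^1(\overline S_0,\ZZ/l)=0$. This is clear if the reduction is smooth. Otherwise, projection from a node identifies a dense open subset of $\overline S_0$ with the complement of a smooth conic in $\PP^2$, which has only constant units and has Picard group $\ZZ/2$.

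The residue along $S_0$ of an $l$-primary element of $\Br(S_{L_\nu})$ therefore comes from the residue field. After subtracting an element of $\Br(L_\nu)$, the Brauer class extends to the smooth locus of the integral model, by purity \cite[Section 3.7]{CTSk}. Both $O$ and $P$ are integral points of that locus, so the class takes the same value at both. Applying this to cup products with the universal torsor, we find that $c$ is orthogonal to the $l$-primary part of $H^1(L_\nu,\Pic\overline S)$. Local duality for tori \cite[I, Section 2]{Milne} shows that $c_l$ vanishes at $\nu$.

\emph{Locally trivial classes of odd order vanish.} The group of locally trivial elements of $H^1(L,T_\Lambda)$ is dual to the group of locally trivial elements of $H^2(L,\Pic\overline S)$ \cite[I, Theorem 4.20]{Milne}. The latter elements die over the splitting field, by Chebotarev's theorem, so they lie in $H^2(W(E_6),\Pic\overline S)$. The $l$-primary part of this group is $H^1(W(E_6),A)$, where $A=\Pic\overline S\otimes\QQ_l/\ZZ_l$.

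Let $\alpha_1,\ldots,\alpha_6$ be the simple roots, with reflections $s_i(a)=a+(a\cdot\alpha_i)\alpha_i$. A cocycle $\xi$ satisfies $s_i\xi(s_i)=-\xi(s_i)$. As $l$ is odd, this forces $\xi(s_i)=\mu_i\alpha_i$ with $\mu_i\in\QQ_l/\ZZ_l$. The $\alpha_i$ form a basis of a primitive sublattice of the unimodular lattice $\Pic\overline S$, so there is $a\in A$ with $a\cdot\alpha_i=\mu_i$ for all $i$. Then $\xi$ agrees with the coboundary of $a$ on a set of generators. Hence $H^1(W(E_6),A)=0$, and $c_l=0$.
\end{proof}

\subsection{The passage to quadratic points.}
The form $Q_x$ need not be isotropic at a given rational point $x$. We get around this by writing $x=P\circ\bar P$.

\begin{lem}\label{lem:open}
Let $\Phi=\Phi_1^{(2)}$. There is an open subset $\Omega\subset\prod_{v\in\Sigma}X(k_v)$, meeting $X(k)$, such that every point of $X(k)\cap\Omega$ is a value of $\Phi$.
\end{lem}

\begin{proof}
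For each $\Lambda\in\mcB(k)$, the points $R$-equivalent to $O$ on $S_\Lambda$ are Zariski dense by Lemma \ref{lem:move}, and they lift to $\mcZ(k)$. So $\mcZ(k)$ is Zariski dense. Choose a $k$-point at which $\mcZ\to X$ is smooth and whose image $O_1$ lies in $X^0$.

Choose a quadratic extension $L_0/k$ such that $A_v=L_0\otimes k_v$ is a field for every non-complex $v\in\Sigma$. Then $Q_{O_1}$ is isotropic over $A_v$ for all $v\in\Sigma$. For finite $v$ this uses $n\geq4$: an anisotropic form of rank $4$ over $k_v$ is the norm form of the quaternion division algebra, which every quadratic extension splits. Consequently $O_1$ has a neighbourhood in $X(A_v)$ all of whose points $P$ lift to $\mcZ(A_v)$ and have $Q_P$ isotropic.

Take a dominant $\varphi$ with $\varphi(0)=O_1$. By weak approximation on $\Res_{L_0/k}\Aff^n$, the points of $X(L_0)$ lying in all these neighbourhoods are Zariski dense in $\Res_{L_0/k}X$. Let $P_0$ be a general one. For each $v\in\Sigma$ it has an open neighbourhood $\mcN_v\subset X^0(A_v)$ on which the following hold:
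\begin{itemize}
\item $P$ lifts to $\mcZ(A_v)$, and $Q_P$ is isotropic over $A_v$;
\item the line $P\bar P$ is transversal to $X$, and $P\circ\bar P\in X^0$;
\item the map $P\mapsto P\circ\bar P$ from $\Res_{L_0/k}X$ to $X$ is smooth.
\end{itemize}
Let $\Omega$ be the product of the images of the $\mcN_v$ under this map. It is open and contains the rational point $P_0\circ\bar P_0$.

Let $x\in X(k)\cap\Omega$. We apply Lemma \ref{lem:sieve} to the space $\PP^n$ of lines through $x$. Let $D$ be the set of lines which meet the locus $\operatorname{rank}Q\leq2$. That locus does not contain $x$, so \eqref{eq:rank} gives $\dim D\leq2\leq n-2$. For $v\in\Sigma$, we ask for a transversal line whose residual pair of points is defined over an algebra isomorphic to $A_v$ and lies in $\mcN_v$. For $v\notin\Sigma$, we ask for a line whose reduction either avoids the locus $\operatorname{rank}Q\leq2$ or is as in ($\Sigma2$). All these conditions are open and non-empty, so some line over $k$ satisfies them.

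Its residual intersection with $X$ is a point $P\in X^0(L)$, where $L/k$ is a quadratic field extension. At the places above $\Sigma$, the point $P$ lifts to $\mcZ$ and $Q_P$ is isotropic. At any other place, $Q_P$ reduces to a form of rank at least $3$ over a finite field of odd characteristic, so it is isotropic by Hensel's lemma. By the Hasse--Minkowski theorem, $Q_P$ is isotropic over $L$. Lemma \ref{lem:lift} gives $P\in\Phi_1(U_1(L))$, and by (P3) the point $x=P\circ\bar P$ is a value of $\Phi$.
\end{proof}

It remains to cover all of $X(k)$. Let $C$ be the closure of $X(k)$ in the compact space $\prod_{v\in\Sigma}X(k_v)$, and let $c=(c_v)\in C$. By Lemma \ref{lem:move} and weak approximation on $\Aff^n$, the set $X(k)\cap\Omega$ is Zariski dense. So it contains a point $b$ such that the line $bc_v$ is transversal to $X$ for every $v\in\Sigma$. We have $(c\circ b)\circ c=b$. By continuity, $c$ has a neighbourhood $\mcN$ with the following property: for all $y,x\in\mcN$, the lines through $y\circ b$ and $x$ are transversal to $X$, and $(y\circ b)\circ x\in\Omega$.

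Fix $y\in X(k)\cap\mcN$ and put $a=y\circ b\in X(k)$. For every $x\in X(k)\cap\mcN$, Lemma \ref{lem:open} gives $a\circ x=\Phi(u)$ for some $k$-point $u$, and then $x=a\circ\Phi(u)$. Finitely many of the sets $\mcN$ cover $C$. This proves Theorem \ref{thm:main}. \qed

\section{Proof of Theorem \ref{thm:classes}}

Any two values of a parametrization are joined by the image of a line, whose degree is bounded in terms of the parametrization. By Theorem \ref{thm:main}, there are therefore finitely many $R$-equivalence classes, and each is the union of the sets of values of finitely many parametrizations. The theorem follows by repeated use of the next lemma.

\begin{lem}
Let $\Psi_1:U_1\to X$ and $\Psi_2:U_2\to X$ be parametrizations with values in the same $R$-equivalence class. Then some parametrization takes all the values of both.
\end{lem}

\begin{proof}
Pick $u_i\in U_i(k)$ and put $y_i=\Psi_i(u_i)$. By Lemma \ref{lem:move}, choose a dominant $\varphi$ and a family $\gamma_s$ with $\gamma_0=\mathrm{id}$ and $\gamma_1=\iota_{y_1}\iota_{y_2}$. Consider
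\[
\Psi(s,u,u',a)=\varphi(a)\circ\bigl(\iota_{\Psi_1(u)}\,\gamma_s\,\iota_{y_2}\,\iota_{\Psi_2(u')}\,\varphi(a)\bigr).
\]
For any fixed $s\in k$, $u\in U_1(k)$ and $u'\in U_2(k)$, every operation in this formula is defined for general $a\in k^n$. For such $a$ we have
\[
\Psi(0,u,u_2,a)=\Psi_1(u),\qquad\Psi(1,u_1,u',a)=\Psi_2(u').\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:one}}

Browning and Vishe \cite{BrowningVishe} prove that a non-singular cubic form in at least $10$ variables over a number field has a non-trivial zero. In particular $X(k)\neq\emptyset$, and by Theorem \ref{thm:classes} it is enough to see that there is only one $R$-equivalence class. We include the short argument, which is essentially that of \cite{Madore} and \cite[Lemma 5.2]{TianZhang}.

Every class is Zariski dense by Lemma \ref{lem:move}, so we need only compare a general pair $x,y\in X(k)$. The forms $Q_x$ and $Q_y$ are non-degenerate of rank at least $5$, hence isotropic over the totally imaginary field $k$. So $x$ and $y$ lift to $X^\flat(k)$, and $\rho(x)=x$, $\rho(y)=y$.

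The dual variety of $X$ is a non-linear hypersurface, so its general secant is a general line. Thus $V_x\cap V_y$ is a general subspace of dimension $n\geq10$, and it cuts out a smooth cubic hypersurface. The rational points of this hypersurface are Zariski dense, by \cite{BrowningVishe} and \cite{Kollar02}. Since $x\notin V_y$ and $y\notin V_x$, the forms $Q_x$ and $Q_y$ are non-degenerate on $V_x\cap V_y$. We can therefore choose a rational point $z$ of the hypersurface with $Q_x(z)Q_y(z)\neq0$. By \eqref{eq:third}, the class of $z$ is both $\rho(x)$ and $\rho(y)$. Hence $x$ and $y$ are $R$-equivalent. \qed

\end{document}
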